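# Spectral traces and the hereditary approximation property

Claude

*Autonomous unpublished manuscript*

**Abstract.** There is a reflexive Banach space with a symmetric basis, all of whose subspaces have the approximation property, on which some nuclear operator has square zero and trace one. Thus the hereditary approximation property does not imply Lidskii's trace formula, which answers a question of Johnson and Szankowski. Nor does it pass to quotients or duals. Also, in a class of Lorentz spaces close to $\ell_2$, the trace formula holds exactly when a rank-one projection is not a sum of commutators in an associated ideal of $B(\mathcal H)$.

## Introduction

Let $X$ be a complex Banach space with the approximation property (AP), so that a nuclear operator $T=\sum\varphi_n\otimes y_n$ on $X$ has a well-defined trace $\operatorname{tr}T=\sum\varphi_n(y_n)$. We say that $X$ has the *Lidskii property* if $\operatorname{tr}T=\sum\lambda_n(T)$ whenever the eigenvalues $\lambda_n(T)$, counted with algebraic multiplicity, are absolutely summable. We say that $X$ has the *hereditary approximation property* (HAP) if all its closed subspaces have the AP.

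On Hilbert space, the dependence of traces on eigenvalues is governed by the span $\operatorname{Com}\mathcal J$ of the commutators of an ideal $\mathcal J$ with $B(\mathcal H)$; see [4]. Kalton [11] described this span spectrally for geometrically stable ideals. Dykema and Kalton [5] deduced that all traces on those ideals are spectral, and showed by a quasi-nilpotent example that some hypothesis on the ideal is needed. Their results were extended in [19].

For Banach spaces much less is known, even about the ordinary trace. Pisier [17] proved the Lidskii property for weak Hilbert spaces, and Johnson and Szankowski [9] proved it for the larger class of $\Gamma$-spaces. As far as we know, all previous examples are asymptotically Hilbertian. The Lidskii property implies the HAP, and the converse is asked in [9]; see also [6], where the Lidskii property is characterized by approximation along nests. To our knowledge it has also been open whether the HAP passes to quotients or duals. Spaces with the HAP must be close to Hilbert space [20]. The first non-Hilbertian ones are due to Johnson [7]. The first with a symmetric basis were found in [8], by requiring the Euclidean distortion of $n$-dimensional subspaces to grow extremely slowly.

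We study the spaces $X_w$ in which the norm of $x$ is equivalent to $(\sum w_n^2x^*(n)^2)^{1/2}$. Here $x^*$ is the decreasing rearrangement of $|x|$, and $w_n\uparrow\infty$ satisfies $w_{n^2}\le Cw_n$. The basic estimate for these spaces is proved in §1.

In §2 we show that $X_w$ has the Lidskii property if and only if $\sum 1/(nw_n)=\infty$. By [11], this condition says that a rank-one projection does not belong to $\operatorname{Com}\mathcal J_w$, where $\mathcal J_w=\{T:\sum s_n(T)/w_n<\infty\}$. In particular, the trace formula holds in some spaces with a symmetric basis whose $n$-dimensional subspaces can be at distance of order at least $\log n$ from Euclidean space.

In §3 we prove the main result: there is a $w$ for which the series converges and yet $X_w$ has the HAP. This answers the questions above in the negative. The difference between subspaces and quotients comes from the fact that vectors which are short in $X_w$, relative to their Euclidean length, are nearly sparse. Resolvents of a covariance matrix formed from sparse vectors approximately preserve sparsity, and they provide the approximating operators on a subspace.

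## 1. Lorentz spaces and Hilbert–Schmidt matrices

We write $\log$ for the logarithm to base $2$. A *weight* is an unbounded nondecreasing function $W:\mathbb R\to[1,\infty)$ such that $W(t)=1$ for $t\le1$ and $W(2t)\le\kappa W(t)$ for some constant $\kappa$. We put $w_r=W(\log r)$. Each sequence $w$ considered in the introduction is equivalent to one of this form. The constants implied by $\lesssim$ depend only on $\kappa$ unless we say otherwise. With $p=\log\kappa$,
$$W(s+t)\lesssim(1+t)^pW(s)\qquad(t\ge0).\tag{1}$$

Let $\Lambda_w$ be the Lorentz sequence space with norm $\|\varphi\|=(\sum\varphi^*(r)^2/w_r^2)^{1/2}$. It is reflexive, and the unit vectors form a symmetric basis [13, §4.e]. Let $X=X_w$ be its dual, and put
$$[x]=\Big(\sum_r w_r^2x^*(r)^2\Big)^{1/2}.$$
We write $|x|_1,|x|_2$ for the $\ell_1$ and $\ell_2$ norms, and $\|\cdot\|_2$ for the Hilbert–Schmidt norm. The first lemma is standard; compare [1].

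**Lemma 1.1.** *We have $\|x\|_X\le[x]\lesssim\|x\|_X$ and $[x]\lesssim|x|_1$.*

*Proof.* The first inequality follows from Cauchy–Schwarz, and the last from $x^*(r)\le|x|_1/r$. For the middle one, suppose $x=x^*$ is finitely supported and let $\varphi_r=\max_{m\ge r}w_m^2x_m$. Then $\varphi(x)\ge[x]^2$. Splitting the range of $m$ dyadically and using (1) gives
$$\|\varphi\|^2\lesssim\sum_{i\ge0}(1+i)^{2p}\sum_r(w_{2^ir}x_{2^ir})^2\lesssim\sum_{i\ge0}(1+i)^{2p}2^{-i}[x]^2\lesssim[x]^2.$$
The second step uses $w_{2^ir}x_{2^ir}\lesssim w_mx_m$ for $2^ir-2^{i-1}<m\le2^ir$. ∎

For a matrix $Z$ with columns $y_n=Ze_n\in X$, let
$$|||Z|||=\Big(\sum_n[y_n]^2\Big)^{1/2}.$$
This is equivalent to the norm of $\ell_2(X)$. Suppose $|||Z|||\le1$. Then $\|Z\|_2\le1$, and $Z$ maps $\ell_2$ boundedly into the closed span of the $y_n$ in $X$. We attach to $Z$ two integer-valued scales, one on the coordinates and one on the singular vectors.

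Let $r_n(a)$ be the position of the coordinate $a$ in an enumeration of the support of $y_n$ by decreasing modulus, with $r_n(a)=\infty$ off the support. Define $\alpha(a)\in\mathbb Z$ by
$$2^{-\alpha(a)-1}<2^{-a}+\sum_n\frac{[y_n]^2}{r_n(a)^2}\le2^{-\alpha(a)}.$$
Put $D=\operatorname{diag}\{2^{-\alpha(a)}\}$ and $\Omega=\operatorname{diag}\{W(\alpha(a))\}$. For $s\ge1$, let $Z_s$ be obtained from $Z$ by retaining the entries with $r_n(a)\le s$.

**Lemma 1.2.**

(i) *$\operatorname{tr}D\le6$. Moreover $[x]\lesssim|\Omega x|_2$ and $|\Omega^{-1}\varphi|_2\lesssim\|\varphi\|$ for all sequences $x,\varphi$.*

(ii) *$Z_sZ_s^*\le s^2D$, and the $a$-th column of $Z_sZ_s^*$ has $\ell_1$ norm at most $s^32^{-\alpha(a)}$.*

(iii) *$\|Z-Z_s\|_2\le1/W(\log s)$.*

*Proof.* We have $\operatorname{tr}D\le2(1+\pi^2/6)<6$. If the coordinates are listed in order of increasing $\alpha$, then the position $r$ of $a$ is at most $6\cdot2^{\alpha(a)}$, so $w_r\lesssim W(\alpha(a))$. The rearrangement inequality gives (i).

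Let $y_n'=Z_se_n$. Then
$$\sum_n|(\xi,y_n')|^2\le\sum_n[y_n]^2\sum_{r_n(a)\le s}|\xi_a|^2\le s^2(D\xi,\xi).$$
The $a$-th column of $Z_sZ_s^*$ has $\ell_1$ norm at most
$$\sum_n|y_n'(a)|\,|y_n'|_1\le\sqrt s\sum_{n:\,r_n(a)\le s}[y_n]^2\le s^32^{-\alpha(a)}.$$
This proves (ii), and (iii) is immediate. ∎

Let $G=Z^*Z$. Choose an orthonormal basis $(f_b)$ of $(\ker Z)^\perp$ with $Gf_b=g_bf_b$. The vectors $u_b=g_b^{-1/2}Zf_b$ are orthonormal. Define integers $\beta(b)\ge0$ by $2^{-\beta(b)-1}<g_b\le2^{-\beta(b)}$, so that $\sum_b2^{-\beta(b)}\le2$. Set
$$\Delta(a,b)=|\alpha(a)-\beta(b)|,\qquad \mu(a,b)=|(Zf_b)_a|^2.$$
We regard $\mu$ as a measure, of mass at most one. For a bounded function $e(a,b)$, let $Z\circ e$ be the operator which vanishes on $\ker Z$ and sends $f_b$ to $(e(a,b)(Zf_b)_a)_a$.

The next proposition says that the two scales nearly agree. It is in the spirit of the nonlinear commutator estimates of [10].

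**Proposition 1.3.** *We have $\int W(\Delta)^2\,d\mu\lesssim1$. Consequently, if $e$ is bounded and $W(\alpha(a))|e(a,b)|\lesssim W(\Delta(a,b))$ for all $a,b$, then*
$$|||Z\circ e|||\lesssim\|\Omega(Z\circ e)\|_2\lesssim1.$$

*Proof.* Let $t\ge1$ be an integer. By Bessel's inequality,
$$\mu\{\beta-\alpha\ge t\}\le\sum_a2^{-\alpha(a)-t}\sum_b|u_b(a)|^2\le6\cdot2^{-t}.$$
By Lemma 1.2(ii), the rows of $Z_s$ with $\alpha(a)\ge m$ form an operator of norm at most $s2^{-m/2}$. Therefore
$$\mu\{\alpha-\beta\ge t\}\le2s^2\sum_b2^{-\beta(b)-t}+2\|Z-Z_s\|_2^2.$$
Taking $s=2^{t/4}$, we get
$$\mu\{\Delta\ge t\}\lesssim2^{-t/2}+\sum_n\sum_{r>2^{t/4}}y_n^*(r)^2.$$
Multiply by $W(t)^2-W(t-1)^2$ and sum over $t$. This gives
$$\int W(\Delta)^2\,d\mu\lesssim1+\sum_tW(t)^22^{-t/2}+\sum_{n,r}W(4\log r)^2y_n^*(r)^2\lesssim1.$$
For the last assertion, apply Lemma 1.2(i) to each column of $Z\circ e$, and note that
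$$\|\Omega(Z\circ e)\|_2^2=\int W(\alpha)^2|e|^2\,d\mu.\qquad∎$$

After rescaling, any nuclear representation $T=\sum\varphi_n\otimes y_n$ on $X$ satisfies $|||Z|||\le1$ and $\sum\|\varphi_n\|^2<\infty$. Define $\Phi:X\to\ell_2$ by $\Phi x=(\varphi_n(x))_n$. Then $T=Z\Phi$, and
$$S=\Phi Z$$
is a Hilbert–Schmidt operator on $\ell_2$. It has the same nonzero eigenvalues as $T$, with the same multiplicities [16, 3.3.4].

**Lemma 1.4.** *Suppose $K_i$ are trace class operators on $\ell_2$ such that $\|ZK_i-Z\|_2\to0$ and $\sup_i|||ZK_i|||<\infty$. Then $\operatorname{tr}(SK_i)\to\sum\varphi_n(y_n)$.*

*Proof.* We have $\operatorname{tr}(SK_i)=\sum_n\varphi_n(ZK_ie_n)$. The matrices $ZK_i$ are bounded in $\ell_2(X)$ and converge entrywise to $Z$. Since finitely supported arrays are dense in $\ell_2(\Lambda_w)$, we may pass to the limit. ∎

## 2. The trace formula

We begin with the obstruction. The construction is a version of Davie's matrix ([3], [13, §2.d]), for which we need to estimate the rows in $\Lambda_w$.

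**Proposition 2.1.** *Suppose $\sum_{k\ge1}1/W(k)<\infty$. Then there is a nuclear operator $T$ on $X_w$ with $T^2=0$ and $\operatorname{tr}T=1$, and $X_w$ has a quotient without the AP.*

*Proof.* For $k\ge0$, let $V_k'$ and $V_k''$ be two copies of the real Euclidean space of dimension $2^k$. Define $T$ on $\bigoplus_k(V_k'\oplus V_k'')$ by
$$T(v',v'')=2^{-k}(v'-v'',\,v'-v'')\qquad(v'\in V_k',\ v''\in V_k'').$$
Then $T^2=0$. Regroup the summands as $E_0=V_0'$ and $E_k=V_{k-1}''\oplus V_k'$ for $k\ge1$. Now $T$ is block tridiagonal, and the blocks in the $k$-th row have norm $O(2^{-k})$. The diagonal block on $E_0$ has trace one, and every other diagonal block has trace zero.

Choose orthonormal bases of the $E_k$ by independent uniform random rotations. For $k\ge3$, each matrix entry in a row belonging to $E_k$ has mean zero and is an $O(2^{-k})$-Lipschitz function of the rotations. By concentration of measure on the rotation groups [14], its modulus exceeds $2^{-5k/4}$ with probability at most $C\exp(-c2^{k/2})$. So we can fix bases for which all these entries are $O(2^{-5k/4})$.

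A row $\varphi_a$ belonging to $E_k$ also has $\ell_2$ norm $O(2^{-k})$. Separating its $2^{k/4}$ largest entries from the others, we obtain
$$\|\varphi_a\|=O\big(2^{-9k/8}+2^{-k}/W(k)\big).$$
There are $O(2^k)$ such rows, so $\sum_a\|\varphi_a\|<\infty$. Thus $T=\sum\varphi_a\otimes e_a$ is nuclear on $X_w$, with square zero and trace one.

Let $V$ be the closure of the range of $T$, and $q:X_w\to X_w/V$ the quotient map. Each $\varphi_a$ annihilates $V$. The tensor $\sum\varphi_a\otimes qe_a$ has trace one and induces the zero operator on $X_w/V$. By Grothendieck's criterion [13, 1.e.4], $X_w/V$ fails the AP. ∎

For the converse we compare partial traces with eigenvalue sums by using subharmonicity of determinants. This technique goes back to Kalton [10], [11]; see also [12] and, for Banach space ideals, [15].

For a trace class operator $A$, let $\ell(A)=\sum\ln(1+2s_n(A))$. Rotfel'd's inequality [2, Theorem IV.2.14] gives $\ell(A+A')\le\ell(A)+\ell(A')$. We write $\det_2$ for the regularized determinant of Hilbert–Schmidt operators [18].

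**Lemma 2.2.** *If $A$ is trace class and $B$ is Hilbert–Schmidt, then*
$$\ln|{\det}_2(1+A+B)|+\operatorname{Re}\operatorname{tr}A\le\ell(A)+7\|B\|_2^2.$$

*Proof.* Split the singular value expansion of $B$ at $1/2$. This gives $B=B'+B''$, where $B'$ has trace norm at most $2\|B\|_2^2$ and $\|B''\|\le1/2$. Then
$${\det}_2(1+A+B)\,e^{\operatorname{tr}(A+B')}={\det}_2(1+B'')\,\det\big(1+(1+B'')^{-1}(A+B')\big).$$
The first factor on the right has modulus at most $\exp(\frac12\|B\|_2^2)$. The second has modulus at most $\exp\ell(A+B')\le\exp(\ell(A)+4\|B\|_2^2)$. Finally, $|\operatorname{tr}B'|\le2\|B\|_2^2$. ∎

Let $T$ be nuclear on $X_w$, and use the notation of §1. Let $P_k$ be the orthogonal projection onto the span of $\{f_b:\beta(b)=k\}$, and put $P_{\le k}=P_0+\dots+P_k$.

**Lemma 2.3.** *Suppose the eigenvalues $\lambda_n$ of $T$ are absolutely summable, with sum $\sigma$. Then there is a summable sequence $\varepsilon_k\ge0$ such that*
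$$|\operatorname{tr}(SP_{\le k})-\sigma|\le W(k)\varepsilon_k+o(1)\qquad(k\to\infty).$$

*Proof.* We first decompose $S$. Let $j(k)=\lfloor\log W(k)\rfloor$, and let $\chi_j$ be the coordinate projection onto the finite set $\{a:W(\alpha(a))\le\kappa2^{j+1}\}$. Put
$$S_k=\Phi\chi_{j(k)}ZP_k.$$
Let $e(a,b)$ be $0$ if $a$ lies in the set defining $\chi_{j(\beta(b))}$, and $1$ otherwise. When $e(a,b)=1$ we have $W(\alpha)>W(2\beta)$. Hence $\alpha>2\beta$, and so $W(\alpha)\le\kappa W(\Delta)$. By Proposition 1.3 and Lemma 1.2(i),
$$S'=(\Phi\Omega^{-1})\,\Omega(Z\circ e)$$
is a product of two Hilbert–Schmidt operators. So $S'$ is trace class, and $S=S'+\sum_kS_k$.

Set
$$v_k=2^{-k}\operatorname{rank}P_k,\qquad\nu_k=2^kW(k)^{-2}\|S_k\|_2^2.$$
Then $\sum v_k\le2$. Since the $u_b$ are orthonormal,
$$\sum_{j(k)=j}\nu_k\le4^{-j}\sum_n\sum_b|\varphi_n(\chi_ju_b)|^2\le4^{-j}\sum_n|\chi_j\varphi_n|_2^2.$$
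Summing over $j$ gives $\sum\nu_k\lesssim\sum_n|\Omega^{-1}\varphi_n|_2^2<\infty$. Thus
$$\eta_k=\sum_i2^{-|i-k|/2}(v_i+\nu_i)$$
is summable.

Now fix $k$ and put
$$r=2^k/W(k),\qquad A=S'+\sum_{i\le k}S_i,\qquad B=\sum_{i>k}S_i.$$
As $k\to\infty$ we have $r\to\infty$, $\ell(rS')=o(r)$, and $\operatorname{tr}A=\operatorname{tr}(SP_{\le k})+o(1)$. For $i\le k$, the inequality $\ln(1+x)\le\sqrt x$ and Hölder's inequality give
$$\ell(rS_i)\le\sqrt{2r}\,(2^iv_i)^{3/4}\|S_i\|_2^{1/2}\le\sqrt2\,rW(k)\,2^{(i-k)/2}(v_i+\nu_i).$$
By (1),
$$r^2\|B\|_2^2=2^k\sum_{i>k}\frac{W(i)^2}{W(k)^2}\,2^{k-i}\nu_i\lesssim rW(k)\eta_k.$$

Consider the subharmonic function
$$u(z)=\ln|{\det}_2(1+zS)|+\operatorname{Re}(z\operatorname{tr}A).$$
Lemma 2.2 shows that $u\le CrW(k)\eta_k+o(r)$ on $|z|=r$. Since $u(0)=0$, the mean of $|u|$ on this circle is at most twice that bound. On the other hand,
$$u(z)=\operatorname{Re}\big(z(\operatorname{tr}A-\sigma)\big)+h(z),\qquad h(z)=\sum_n\ln|1+z\lambda_n|.$$
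The function $h$ is subharmonic, vanishes at $0$, and is at most $\sum\ln(1+r|\lambda_n|)=o(r)$ on the circle. So the mean of $|h|$ is $o(r)$. It follows that
$$\tfrac2\pi\,r\,|\operatorname{tr}A-\sigma|\le2CrW(k)\eta_k+o(r),$$
which proves the lemma. ∎

**Theorem 2.4.** *For every weight, the following conditions are equivalent:*

(i) *$X_w$ has the Lidskii property.*

(ii) *Every nuclear operator on $X_w$ with square zero has trace zero.*

(iii) *Every quotient of $X_w$ has the AP.*

(iv) *$\sum1/(nw_n)=\infty$.*

(v) *A rank-one projection does not belong to $\operatorname{Com}\mathcal J_w$.*

*Proof.* The ideal $\mathcal J_w$ is a Banach ideal. By [11, Theorem 3.3], an element of such an ideal is a sum of commutators if and only if the diagonal operator formed from the Cesàro means of its eigenvalues lies in the ideal. For a rank-one projection these means are $1/n$. So (iv) and (v) are equivalent. Also, (iv) is equivalent to $\sum1/W(k)=\infty$.

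Clearly (i) implies (ii). Suppose $X_w/V$ fails the AP. Lifting a tensor given by Grothendieck's criterion, we get a nuclear operator of trace one on $X_w$ which vanishes on $V$ and has range in $V$. Thus (ii) implies (iii). By Proposition 2.1, (iii) implies (iv).

Assume (iv), and let $T$ be as in Lemma 2.3. For $k\ge1$ put
$$\delta_k=\min\{W(t)/t:t=1,\dots,k\},\qquad b_k=\delta_k/W(k)\le1/W(k).$$
Then $\sum b_k=\infty$. This is clear if $\inf\delta_k>0$. Otherwise $(b_k)$ is a nonincreasing sequence with $b_k=1/k$ infinitely often, and such a sequence is not summable.

Given $N$, choose a finitely supported sequence $(a_k)_{k\ge N}$ with $0\le a_k\le b_k$ and $\sum a_k=1$. Let
$$K_N=\sum_ka_kP_{\le k},\qquad m(t)=\sum_{k\ge t}a_k,\qquad M=\operatorname{diag}\{m(\alpha(a))\}.$$
Then $ZK_N-MZ=Z\circ e$, where $e=m(\beta)-m(\alpha)$. We claim that $W(\alpha)|e|\le\kappa W(\Delta)$.

If $\Delta\ge\alpha/2$, the claim follows from $|e|\le1$. If $0<\Delta<\alpha/2$, then $|e|$ is a sum of $\Delta$ terms $a_k$, each with $k>\alpha/2>\Delta$. Each of them is at most
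$$\frac{W(\Delta)}{\Delta\,W(k)}\le\frac{\kappa W(\Delta)}{\Delta\,W(\alpha)}.$$
This proves the claim.

Since $M$ is a diagonal contraction, Proposition 1.3 gives $|||ZK_N|||\lesssim1$. Also $\|ZK_N-Z\|_2\to0$, because $m(\beta)=1$ for $\beta\le N$. By Lemma 1.4, $\operatorname{tr}(SK_N)\to\operatorname{tr}T$. But by Lemma 2.3,
$$|\operatorname{tr}(SK_N)-\sigma|\le\sum_{k\ge N}a_kW(k)\varepsilon_k+o(1)\le\sum_{k\ge N}\varepsilon_k+o(1)\longrightarrow0.$$
Hence $\operatorname{tr}T=\sigma$, and (i) holds. ∎

**Corollary 2.5.** *The Lorentz space $\Lambda_w$ has the Lidskii property if and only if it has the HAP, and this happens if and only if $\sum1/(nw_n)=\infty$.*

*Proof.* For reflexive spaces, both the AP and the Lidskii property pass to duals. The subspaces of $\Lambda_w$ are the duals of the quotients of $X_w$. ∎

For example, if $w_n=(\log n)^c$ for $n\ge2$, where $c>0$, then $X_w$ and $\Lambda_w$ have the Lidskii property exactly when $c\le1$. The first $n$ unit vectors of $X_w$ span a space whose distance from Euclidean space is at least a constant times $w_n$, since $[\sum_{r\le n}\pm e_r]\gtrsim\sqrt n\,w_n$.

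## 3. The hereditary approximation property

In contrast with Corollary 2.5, the subspaces of $X_w$ can all have the AP when the series converges. In this section all weights satisfy
$$W(2t)\le4W(t)\quad\text{and}\quad W(t)\ge t\qquad\text{for all }t,\tag{2}$$
so the implied constants are absolute.

Put $t_k=2^{-k}$ and $\theta_k(x)=t_k/(x+t_k)$. For a bounded operator $Z$ on $\ell_2$, let
$$Y_k(Z)=Z\theta_k(Z^*Z)=t_k(ZZ^*+t_k)^{-1}Z.$$
Then $\|Y_k(Z)\|\le\frac12\sqrt{t_k}$. Moreover, $Y_k(Z)$ is $t_k$ times the upper right corner of the resolvent of
$$\begin{pmatrix}0&Z\\Z^*&0\end{pmatrix}$$
at $i\sqrt{t_k}$. The resolvent identity therefore gives
$$\|Y_k(Z)-Y_k(Z')\|\le\|Z-Z'\|,\qquad\operatorname{rank}\big(Y_k(Z)-Y_k(Z')\big)\le2\operatorname{rank}(Z-Z').\tag{3}$$

Suppose now that $|||Z|||\le1$. Given an integer $R\ge1$, let $\Pi_k$ be the coordinate projection onto $\{a:|\alpha(a)-k|\le R\}$. The following lemma is where we exploit sparsity.

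**Lemma 3.1.** *For each $R$ and each $\varepsilon>0$ there is a constant $\Gamma(R,\varepsilon)$ with the following property. For every weight satisfying (2), every $Z$ with $|||Z|||\le1$ and every finite set $I\subset\mathbb Z$, we can write*
$$\sum_{k\in I}\Pi_kY_k(Z)=U+V,\qquad\Big(\sum_n|Ue_n|_1^2\Big)^{1/2}\le\Gamma(R,\varepsilon),\qquad\|V\|_2\le\varepsilon.$$
*The nonzero rows of $V$ satisfy $\alpha(a)\le R+\max I$.*

*Proof.* Let $0<\eta<1$. Choose $s$ with $\log s\ge\eta^{-2}$, and then an integer $R'$ with $s^22^{-R'}\le\eta^2$. Let $Z^{(k)}$ consist of the rows of $Z_s$ for which $|\alpha(a)-k|\le R'$. We consider the three parts of $Z-Z^{(k)}$ in turn.

The rows of $Z_s$ with $\alpha(a)>k+R'$ form an operator of norm at most $\eta\sqrt{t_k}$, by Lemma 1.2(ii).

The rows of $Z_s$ with $\alpha(a)<k-R'$ form an operator of rank at most $p_k=\#\{a:\alpha(a)<k-R'\}$, and
$$\sum_kt_kp_k=2^{-R'}\operatorname{tr}D\le6\eta^2.$$

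Finally, $\|Z-Z_s\|_2\le\eta^2$ by Lemma 1.2(iii) and (2). If $q_k$ is the number of singular values of $Z-Z_s$ which exceed $\eta\sqrt{t_k}$, then
$$\sum_kt_kq_k\le2\eta^{-2}\|Z-Z_s\|_2^2\le2\eta^2.$$

Thus $Z-Z^{(k)}$ is the sum of an operator of rank at most $p_k+q_k$ and an operator of norm at most $2\eta\sqrt{t_k}$. Applying (3) to these two perturbations successively, we get
$$Y_k(Z)=Y_k(Z^{(k)})+F_k+H_k,$$
where
$$\operatorname{rank}F_k\le2(p_k+q_k),\qquad\|F_k\|\le\sqrt{t_k},\qquad\|H_k\|\le2\eta\sqrt{t_k}.$$

Let $C_k=t_k^{-1}Z^{(k)}Z^{(k)*}$. By Lemma 1.2(ii), $C_k$ has norm at most $s^32^{R'}$ both on $\ell_2$ and on $\ell_1$. Choose a real polynomial $Q$ such that
$$\sqrt x\,\big|Q(x)-(1+x)^{-1}\big|\le\eta\qquad(0\le x\le s^32^{R'}).$$
Since $Y_k(Z^{(k)})=(1+C_k)^{-1}Z^{(k)}$, we obtain
$$Y_k(Z)=Q(C_k)Z^{(k)}+F_k+H_k',\qquad\|H_k'\|\le3\eta\sqrt{t_k}.$$
The norm of $Q(C_k)$ on $\ell_1$ is at most a constant $\Gamma_1$ depending only on $\eta$. Define
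$$U=\sum_{k\in I}\Pi_kQ(C_k)Z^{(k)},\qquad V=\sum_{k\in I}\Pi_k(F_k+H_k').$$

Each row of $Z_s$ occurs in at most $2R'+1$ of the $Z^{(k)}$. Hence
$$|Ue_n|_1\le\Gamma_1(2R'+1)|Z_se_n|_1\le\Gamma_1(2R'+1)\sqrt s\,[y_n].$$
Each coordinate occurs in at most $2R+1$ of the $\Pi_k$, and $\sum_kt_k\operatorname{rank}\Pi_k\le2^{R+1}\operatorname{tr}D$. Hence
$$\|V\|_2^2\lesssim R\sum_kt_k\big(p_k+q_k+\eta^2\operatorname{rank}\Pi_k\big)\lesssim R\,2^R\eta^2.$$
It remains to choose $\eta$ small in terms of $R$ and $\varepsilon$. ∎

For an integer $L\ge1$, define
$$m_L(x)=\frac1L\sum_{k=L+1}^{2L}\frac{x}{x+t_k}.$$
Proposition 1.3 by itself would bound $Zm_L(Z^*Z)$ in terms of $W(L)/L$. Lemma 3.1 allows us to remove this dependence.

**Proposition 3.2.** *For all $\gamma,t_0\ge1$ there is a number $N(\gamma,t_0)$ with the following property. Suppose $W$ satisfies (2), $L\ge N(\gamma,t_0)$ is an integer, and*
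$$W(L)\le\gamma L,\qquad W(t)\ge\gamma t\quad(t_0\le t\le L).$$
*Then $|||Zm_L(Z^*Z)|||\le C$ whenever $|||Z|||\le1$, where $C$ is an absolute constant.*

*Proof.* Choose an integer $R\ge2t_0$ with $2^{R/2}\ge\gamma$, and let
$$N(\gamma,t_0)=\max\{R,\Gamma(R,1/\gamma)\}.$$
Put $I=\{L+1,\dots,2L\}$, and let $\Pi_k^+$ be the coordinate projection onto $\{a:\alpha(a)>k+R\}$. Then
$$Z-Zm_L(G)=\frac1L\sum_{k\in I}Y_k(Z)=\frac1L\sum_{k\in I}\Pi_k^+Z+\frac1L\sum_{k\in I}\Pi_kY_k(Z)+Z\circ e,\tag{4}$$
where
$$e(a,b)=\frac1L\sum_{k\in I,\ k>\alpha(a)+R}\theta_k(g_b)-\frac1L\sum_{k\in I,\ k<\alpha(a)-R}\big(1-\theta_k(g_b)\big).$$

The first term on the right of (4) is a diagonal contraction applied to $Z$, so it is bounded in $|||\cdot|||$.

Write the second term as $(U+V)/L$, using Lemma 3.1 with $\varepsilon=1/\gamma$. By Lemma 1.1, $|||U|||\lesssim\Gamma(R,1/\gamma)\le L$. By Lemma 1.2(i),
$$|||V|||\lesssim W(2L+R)\|V\|_2\lesssim W(L)/\gamma\le L.$$

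For the third term, it suffices by Proposition 1.3 to show that $W(\alpha)|e|\lesssim W(\Delta)$. We have $|e|\le1$, and
$$\theta_k(g_b)\le\min(1,2^{\beta+1-k}),\qquad1-\theta_k(g_b)\le\min(1,2^{k-\beta}).$$
Therefore
$$L|e|\le2\sum_{i>R}\min(1,2^{\Delta+1-i})\lesssim\begin{cases}2^{-R/2}&\text{if }\Delta\le R/2,\\ \Delta&\text{if }\Delta>R/2.\end{cases}$$

Suppose first that $\alpha\le4L$, so that $W(\alpha)\le16W(L)\le16\gamma L$.

- If $\Delta\le R/2$, then $W(\alpha)|e|\lesssim\gamma2^{-R/2}\le1$.
- If $R/2<\Delta\le L$, then $W(\alpha)|e|\lesssim\gamma\Delta\le W(\Delta)$, since $\Delta\ge t_0$.
- If $\Delta>L$, then $W(\alpha)|e|\le16W(L)\le16W(\Delta)$.

Now suppose that $\alpha>4L$. If $\Delta\ge\alpha/4$, then $W(\alpha)|e|\le16W(\Delta)$. Otherwise $\beta>3\alpha/4$, while $k<\alpha/2$ for all $k\in I$. The first sum in $e$ is then empty and $|e|\le2^{-\alpha/4}$, so $W(\alpha)|e|\lesssim1$ by (1). ∎

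**Theorem 3.3.** *There is a weight such that $\sum1/(nw_n)<\infty$ and every closed subspace of $X_w$ has the AP.*

*Proof.* Let $L_0=1$. Choose integers $L_i$ inductively so that
$$L_i\ge2L_{i-1}\quad\text{and}\quad L_i\ge N(2^i,2L_{i-1}).$$
This is possible because $N(\gamma,t_0)$ does not depend on the weight. Set $W(t)=1$ for $t\le1$, and
$$W(t)=\min\Big\{\frac{2^{i-1}t^2}{L_{i-1}},\ 2^iL_i\Big\}\qquad(L_{i-1}\le t\le L_i).$$
Then $W$ is continuous and nondecreasing, $W(t)\ge t$, and $W(t)/t^2$ is nonincreasing on $[1,\infty)$. So $W$ is a weight satisfying (2). Moreover,
$$\sum_{L_{i-1}<k\le L_i}\frac1{W(k)}\le\frac{L_{i-1}}{2^{i-1}}\sum_{k>L_{i-1}}\frac1{k^2}+\frac1{2^i}\le\frac3{2^i},$$
and hence $\sum1/(nw_n)<\infty$. Finally, $W(L_i)=2^iL_i$, and $W(t)\ge2^it$ for $2L_{i-1}\le t\le L_i$. Thus Proposition 3.2 applies to every $L=L_i$, with the same constant $C$.

Let $E$ be a closed subspace of $X_w$. Suppose $y_n\in E$ and $\varphi_n\in E^*$ satisfy $\sum\|\varphi_n\|\|y_n\|<\infty$ and
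$$\sum_n\varphi_n(y)y_n=0\qquad(y\in E).$$
By Grothendieck's criterion, we must show that $\sum\varphi_n(y_n)=0$.

Extend the $\varphi_n$ to $X_w$ with the same norms, and form $Z$, $\Phi$, $G$ and $S$ as in §1. Since $Z$ maps $\ell_2$ into $E$, we have $ZS=Z\Phi Z=0$. Hence $GS=0$.

Let $K_i=m_{L_i}(G)$. This is a bounded operator multiplied on the right by $G$. So $K_i$ is trace class and $K_iS=0$, which gives
$$\operatorname{tr}(SK_i)=\operatorname{tr}(K_iS)=0.$$
Since $0\le m_L\le1$ and $m_L(x)\to1$ for each $x>0$ as $L\to\infty$, we have $\|ZK_i-Z\|_2\to0$. By Proposition 3.2, $|||ZK_i|||\le C$ for all $i$. Lemma 1.4 now yields $\sum\varphi_n(y_n)=0$. ∎

Combining Theorem 3.3 with Proposition 2.1 and Corollary 2.5, we obtain the result announced in the introduction.

**Corollary 3.4.** *There is a reflexive Banach space $X$ with a symmetric basis and the HAP such that:*

(i) *some nuclear operator $T$ on $X$ has $T^2=0$ and $\operatorname{tr}T=1$, so that $X$ fails the Lidskii property;*

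(ii) *some quotient of $X$ fails the AP;*

(iii) *$X^*$ fails the HAP.*
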